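\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\Sc}{{\rm R}}
\newcommand{\Rm}{{\rm Rm}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\rr}{r_{\rm Rm}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\osc}{osc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Diameter estimates for four dimensional Ricci flows]{Diameter and integral curvature estimates for four dimensional Ricci flows without curvature assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove estimates which hold for every Ricci flow on a closed four-manifold, up to its first singular time. The diameter lies in $L^p$ in time for every $p<\infty$, and at each time it is at most $C_\ep(1+\max|\Sc|)^\ep$ for every $\ep>0$. This answers the four dimensional form of Perelman's bounded diameter problem up to a subpolynomial factor. Outside the region modelled on $S^2\times\R^2$, the curvature tensor is uniformly bounded in $L^p$ on time slices for all $p<\frac32$. For non-collapsed limits of such flows, the times at which a singularity other than a flat cone occurs form a set of Hausdorff dimension at most $\frac12$.
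\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is {\bf unconditional} estimates for four dimensional solutions of Hamilton's Ricci flow $\partial_tg=-2\Ric$ \cite{Ham}. The integral curvature estimates of Simon \cite{Si}, Bamler-Zhang \cite{BZ} and Liu-Simon \cite{LS}, and the distance estimates which accompany them, require the scalar curvature to be bounded, pointwise or in $L^p$ for some $p>2$. Such a bound fails as soon as a non-flat shrinking soliton occurs as a blow-up limit, and according to the preprint \cite{OAI} the pointwise bound excludes singularities altogether. We therefore drop it and consider the setting:

\medskip
\noindent({\bf A}): $(M^4,g(t))_{t\in[0,T)}$, $T<\infty$, is a Ricci flow on a closed, connected manifold.
\medskip

Perelman's monotonicity formula \cite{Per} bounds the pointed Nash entropy $\cN$ of such a solution from below. The volume is bounded above, because the scalar curvature is bounded below. After scaling, and passing to the orientation cover if necessary, we are in the setting:

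\medskip
\noindent({\bf B}): $(M^4,g(t))_{t\in[0,2)}$ is a Ricci flow on a closed, connected, orientable manifold, with $\Vol_{g(t)}(M)\le\Lambda$ and $\cN_{(x,t)}(\tau)\ge-\Lambda$ for all $x\in M$ and $0<\tau\le t<2$.
\medskip

Perelman \cite[13.2]{Per} raised the problem of bounding the diameter up to the first singular time. In dimension three it was solved by Gianniotis \cite{Gi} for Type I solutions and by Fang-Li \cite{FL2} in general. For mean curvature flow see Gianniotis-Haslhofer \cite{GH} and Huang-Jiang \cite{HJ}. In all these cases the region of high curvature is one dimensional. In dimension four it can be two dimensional, and the singularity models have not been classified. Our main result is the following.

\begin{thm}\label{diamIntro}
Let $(M^4,g(t))_{t\in[0,2)}$ be as in ({\bf B}). For all $p\in[1,\infty)$ and $\ep>0$,
\begin{align*}
i)&\quad\int_1^2\big(\diam_{g(t)}M\big)^p\,dt\le C(\Lambda,p),\\
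ii)&\quad\diam_{g(t)}M\le C(\Lambda,\ep)\big(1+\max_M|\Sc_{g(t)}|\big)^\ep\quad\text{for all }t\in[1,2).
\end{align*}
In setting ({\bf A}) both estimates hold on $[0,T)$, with constants depending on the solution.
\end{thm}

\begin{rem}
By i), for all $\ep>0$ and $k<\infty$ the set of times at which the diameter exceeds $\tau^{-\ep}$ has measure $O(\tau^k)$ as $\tau\to0$. We do not prove the case $p=\infty$, which would be the uniform diameter bound itself.
\end{rem}

The range $p<2$ of i) follows from known results. Topping \cite{Top} estimates the diameter by $\int_M|\Sc|^{3/2}dV$, and this integral is in $L^p$ in time for $p<2$ by the curvature estimates in \cite{Bam2,FL1}. The solution on $S^2\times T^2$ shows that this argument cannot reach $p=2$.

The same solution shows that the bound $\sup_t\int_M|\Rm|\,dV<\infty$ of Fang-Li \cite{FL2} fails for every exponent larger than one. Our second result says that $S^2\times\R^2$ is the only cause of this. Let $\cB_\eta(t)$ be the set of $x\in M$ at which $\Sc>0$ and $|\Rm-\Sc\,\Pi|\le\eta\Sc$ at time $t$. Here $\Pi$ is the curvature tensor of $S^2\times\R^2$ with scalar curvature one, carried to $T_xM$ by some linear isometry.

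\begin{thm}\label{intIntro}
Let $(M^4,g(t))_{t\in[0,2)}$ be as in ({\bf B}), let $\eta>0$ and $1\le p<\frac32$. Then
\[
\int_{M\setminus\cB_\eta(t)}|\Rm_{g(t)}|^p\,dV_{g(t)}\le C(\Lambda,\eta,p)\quad\text{for all }t\in[1,2).
\]
\end{thm}

\begin{rem}
The solution on $S^3\times S^1$ shows that the estimate is false for $p>\frac32$.
\end{rem}

The method also applies to the non-collapsed limit spaces of \cite{Bam2,FL1}. We call $t$ a \emph{singular time} of such a space if some point at time $t$ has no tangent flow which is a flat cone $\R^4/\Gamma$ at negative times, the trivial group being allowed. In dimension four these times form a set of measure zero, by \cite{FL2}. For three dimensional singular Ricci flows, Kleiner-Lott \cite{KL} bounded the dimension of the set of singular times by $\frac12$. We obtain this number in dimension four.

\begin{thm}\label{timeIntro}
Let $Z$ be a non-collapsed limit, in the sense of \cite{FL1}, of Ricci flows on closed orientable four-manifolds. The set of singular times of $Z$ has Hausdorff dimension at most $\frac12$.
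\end{thm}

Near $S^2\times\R^2$, a time slice resembles a family of small spheres over a plane domain $\{u>t\}$, where $u$ is the time at which the sphere disappears. A shortest path may be forced to follow the boundary of this domain, and a dimension count alone allows that boundary to fill the plane. The proofs deal with this in three steps.
\begin{itemize}
\item[(a)] We introduce almost cylindrical regions, called sheets, in which the metric has $N$ derivatives in the flat directions on a scale which may be far larger than the spheres. The flow reproduces this structure with no loss in the constants. This is the main new point.
\item[(b)] On a sheet, $u$ is close to polynomials, so that its level sets can be counted like algebraic curves. This device is Yomdin's \cite{Yom,YC}. In mean curvature flow, the fine structure of cylindrical singularities has been studied by Colding-Minicozzi \cite{CM}, Sun-Wang-Xue \cite{SWX} and Bamler-Lai \cite{BL}.
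\item[(c)] All other singularity models are handled by the quantitative stratification of Cheeger-Naber \cite{CN}, in the form developed for the Ricci flow by Bamler \cite{Bam2} and Fang-Li \cite{FL1}.
\end{itemize}
No canonical neighbourhood theorem is used.

\section{Covering, diameter and integral estimates in four dimensions}\label{sec:global}

Bamler \cite{Bam1,Bam2} and Fang-Li \cite{FL1} study a Ricci flow by means of its conjugate heat kernel measures $\nu_{X;s}$, where $X=(x,t)$ and $s\le t$. We first state the results of theirs which we need, in setting ({\bf B}) and for points with time at least $1$. Let $W_s(X,X')$ be the $W_1$-Wasserstein distance of $\nu_{X;s}$ and $\nu_{X';s}$ with respect to $g(s)$. For $X'=(x',t')$ with $t'\le t$ put
\[
d^*(X,X')=\inf_{1/2\le s\le t'}\max\{\sqrt{t-s},\,W_s(X,X')\}.
\]
We write $\diam^*$ for the corresponding diameter. The curvature radius $\rr(X)$ is the supremum of all $r\le\frac12$ such that $|\Rm|\le r^{-2}$ on $B_{g(t)}(x,r)\times[t-r^2,t]$. It is $1$-Lipschitz on each time slice.

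\begin{itemize}
\item[(F1)] $W_s$ is non-decreasing in $s$, and $d^*$ is a metric. The function $\tau\mapsto\cN_X(\tau)$ is non-positive and non-increasing. See \cite[Sections 2 and 5]{Bam1} and \cite[Definition 1.2]{FL1}.

\item[(F2)] A \emph{centre of $X$ at time $s$} is a point $z$ with $\int d_{g(s)}^2(z,\cdot)\,d\nu_{X;s}\le19(t-s)$. Centres exist \cite[Section 3]{Bam1}. By Chebyshev's inequality, the closed ball of radius $9\sqrt{t-s}$ about a centre has $\nu_{X;s}$-measure at least $\frac34$.

\item[(F3)] For $s\ge\frac12$ we have $\Sc_{g(s)}\ge-4$ and
$\int\Sc\,d\nu_{X;s}\le\min\{\Sc(X),\frac2{t-s}\}$.
This follows from $(\partial_t-\Delta)\Sc=2|\Ric|^2$ and \cite[Proposition 5.13]{Bam1}.

\item[(F4)] A set with $\diam^*\le r\le\frac1{10}$ is the union of $C_1=C_1(\Lambda)$ sets with $\diam^*\le r/2$. The space $M\times[1,2)$ is the union of $C(\Lambda,r)$ sets with $\diam^*\le r$. See \cite[Theorems 6.2 and 9.11]{Bam1}.

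\item[(F5)] There are universal constants $A_1\ge1$ and $\ep_1>0$ such that the following holds for $r\le\frac12$. If $\rr(X)\ge A_1r$ and $d^*(X,(x',t))\le r$, then $x'\in B_{g(t)}(x,A_1r)$. If $\rr(X)\ge r$, then $\Vol_{g(t)}B_{g(t)}(x,r)\ge c(\Lambda)r^4$. If $\cN_X(r^2)\ge-\ep_1$, then $\rr(X)\ge\ep_1r$. See \cite[Corollary 9.6, Theorems 6.1 and 10.2]{Bam1}.

\item[(F6)] $\int_1^2\Vol_{g(t)}\{\rr(\cdot,t)\le r\}\,dt\le C(\Lambda)r^{7/2}$. This follows from (F4) and \cite[Theorem 1.12]{FL1}; see also \cite{Bam2}.

\item[(F7)] Take a sequence of such solutions with base points, shift the base times to $0$, and rescale by factors tending to infinity. The parts at times $\le0$ subconverge, with respect to $d^*$ and in the pointed Gromov-Hausdorff sense, to a space $(Z,d_Z)$. Metrics and conjugate heat kernels converge smoothly on the regular part, which has full measure, and Nash entropies converge. Suppose that a point $z$ at time $0$ has constant Nash entropy. Then at negative times the potential of its kernel satisfies $\Ric+\nabla^2f_z=\frac{g}{2|t|}$, and the regular part is the self-similar flow on the regular part of a complete, connected shrinking soliton $\cO$ with isolated orbifold singularities. If $W_s(z,z')$ is independent of $s$ for two points at time $0$, then it equals $d_Z(z,z')$. See \cite[Theorems 1.3--1.9]{FL1} and \cite[Section 2]{Bam2}.
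\end{itemize}

We use the notation
\[
\gamma=2g_{S^2},\qquad\bar g_\tau=\tau\gamma+dy_1^2+dy_2^2,\qquad Q(L)=[-L,L]^2,\qquad\cC(L)=S^2\times Q(L).
\]
Thus $t\mapsto\bar g_{-t}$ is the shrinking cylinder, and $\bar g_\tau$ has scalar curvature $1/\tau$. For $r\le\frac1{10}$ and small $\zeta>0$, we call $X=(x,t)$ \emph{$(\zeta,r)$-cylindrical} if there is an embedding $\Psi:\cC(1/\zeta)\to M$ such that, for all $\tau\in[\zeta,3]$,
\begin{itemize}
\item $r^{-2}\Psi^*g(t-\tau r^2)$ is $\zeta$-close to $\bar g_\tau$ in $C^{[1/\zeta]}(\bar g_\tau)$, and
\item all centres of $X$ at time $t-\tau r^2$ lie in $\Psi(\cC(20\sqrt\tau))$.
\end{itemize}
We call $X$ \emph{$(\beta,r)$-pinched} if $\cN_X(\beta r^2)-\cN_X(r^2/\beta)\le\beta$.

The first step towards a covering of the time slices is a version of the cone splitting principle of \cite{Bam2,FL1}.

\begin{lem}\label{split}
For $\lambda\in(0,1)$ and small $\zeta>0$ there is $\beta=\beta(\Lambda,\lambda,\zeta)\in(0,\frac1{10})$ with the following property. Let $r\le\beta$, and let $E\subseteq M\times\{t\}$ satisfy $\diam^*E\le r$. Assume that all points of $E$ are $(\beta,r)$-pinched and have $\rr<A_1r$.
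\begin{itemize}
\item[i)] Either $E$ contains a $(\zeta,r)$-cylindrical point, or $E$ is the union of at most $3/\lambda$ sets with $\diam^*\le\lambda r$.
\item[ii)] If $r^2\Sc\le\beta$ on $E$, then $\diam^*E\le\lambda r$.
\end{itemize}
\end{lem}

\begin{proof}
Take counterexamples $E_i$, $r_i$ with $\beta_i\to0$. Choose base points $X_i\in E_i$, rescale by $r_i^{-2}$ and apply (F7). We may assume that $X_i\to z$ and that $E_i$ converges in the Hausdorff sense to a compact set $E$ of diameter at most $1$. Every $w\in E$ has constant Nash entropy.

Write $\cO=\cO'\times\R^k$ with $k$ maximal. If $k\ge1$, then $\cO$ is smooth, since its singularities are isolated. The function $f_w-f_z$ has vanishing Hessian, so at each time it is an affine function on $\R^k$. As $\nu_{z;s}$ is Gaussian in the $\R^k$ direction, $\nu_{w;s}$ is the translate of $\nu_{z;s}$ by a vector $a(w)\in\R^k$. Both densities solve the conjugate heat equation, so $a(w)$ does not depend on $s$. Hence $W_s(w,w')=|a(w)-a(w')|$ for all $s$, and $a$ embeds $E$ isometrically in $\R^k$.

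The case $\cO=\R^4$ cannot occur, for then $\cN_z\equiv0$, and (F5) gives $\rr(X_i)/r_i\to\infty$. If $k\ge2$, the classification of two dimensional shrinking solitons and orientability leave only $\cO=S^2\times\R^2$. Smooth convergence and (F2) then show that $X_i$ is $(\zeta,r_i)$-cylindrical for large $i$. If $k\le1$, then $E$ is the union of at most $3/\lambda$ sets of diameter at most $\lambda/2$. In both cases i) holds for large $i$.

In the situation of ii), (F3) gives $\Sc\equiv0$ on $\cO$. Then $\Ric\equiv0$ and $\nabla^2f_z=\frac g{2|t|}$. If $\cO$ were smooth it would be $\R^4$. So $k=0$ and $E$ is a single point, and ii) holds for large $i$.
\end{proof}

In the cylindrical case of this lemma, a covering by sets of diameter $\lambda r$ needs about $\lambda^{-2}$ sets, which is too many to control lengths. The next theorem replaces that count. It is proved in Section \ref{sec:local}.

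\begin{thm}\label{local}
For $\ep,\eta\in(0,1]$ there is $\zeta>0$ with the following property. Let $E\subseteq M\times\{t\}$ satisfy $\diam^*E\le r$ and contain a $(\zeta,r)$-cylindrical point. Then $E$ is a finite union of sets $E_a$ and $U_b$, and there are numbers $r_a,\rho_b\in(0,r/2]$, such that
\begin{itemize}
\item[i)] $\diam^*E_a\le r_a$ and $\sum_ar_a^{1+\ep}\le\frac14r^{1+\ep}$;
\item[ii)] $U_b\subseteq\cB_\eta(t)$ and $\sum_b\rho_b^\ep\diam_{g(t)}U_b\le r^{1+\ep}$;
\item[iii)] $\Sc\ge\frac12r_a^{-2}$ on $E_a$, and $\Sc\ge\frac12\rho_b^{-2}$ on $U_b$.
\end{itemize}
\end{thm}

Combining the two statements gives a covering of a whole time slice.

\begin{thm}\label{cover}
Let $(M^4,g(t))_{t\in[0,2)}$ be as in ({\bf B}), let $\ep,\eta\in(0,1]$ and $t\in[1,2)$. Then $M$ is a finite union of sets $V_i$, and there are numbers $\rho_i>0$ and $\ell_i\ge\diam_{g(t)}V_i$, such that with $C=C(\Lambda,\ep,\eta)$:
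\begin{itemize}
\item[i)] $\sum_i\ell_i\rho_i^\ep\le C$, and $\rr(\cdot,t)\le C\rho_i$ on $V_i$;
\item[ii)] either $V_i\subseteq\cB_\eta(t)$, or $\ell_i=2\rho_i$ and $V_i$ lies in a ball of radius $\rho_i$ on which $|\Rm_{g(t)}|\le\rho_i^{-2}$;
\item[iii)] $\sum_i\ell_i\le C(1+\max_M|\Sc_{g(t)}|)^{\ep/2}$.
\end{itemize}
\end{thm}

\begin{proof}
Choose $\lambda$ with $3\lambda^\ep\le\frac14$, then $\zeta$ from Theorem \ref{local} and $\beta$ from Lemma \ref{split}. Put $r_*=\frac\beta2(1+\max_M|\Sc_{g(t)}|)^{-1/2}$.

A \emph{piece} is a triple $(E,r,m)$, where $E\subseteq M\times\{t\}$ is non-empty, $\diam^*E\le r\le\beta$, and $m\ge0$ is an integer. By (F4) we can begin with at most $C$ pieces $(E,\beta,0)$ which cover the time slice. Each piece is treated as follows.

If $\rr\ge A_1r$ somewhere on $E$, we stop and make $E$ one of the $V_i$, with $\rho_i=A_1r$ and $\ell_i=2\rho_i$. It satisfies ii) by (F5).

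Otherwise let $E'$ be the set of $(\beta,r)$-pinched points of $E$. Using (F4), split $E\setminus E'$ into at most $C_1$ pieces of radius $r/2$ and label $m+1$. Split $E'$ into pieces of label $m$ by the first of these rules which applies:
\begin{itemize}
\item if $r\le r_*$, then $E'$ is a single piece of radius $\lambda r$, by Lemma \ref{split} ii);
\item if $E'$ contains no $(\zeta,r)$-cylindrical point, split it into at most $3/\lambda$ pieces of radius $\lambda r$;
\item otherwise apply Theorem \ref{local}. The $(E_a,r_a,m)$ are the new pieces. Each $U_b$ becomes one of the $V_i$, with $\rho_i=\rho_b$ and $\ell_i=\diam_{g(t)}U_b$.
\end{itemize}

On every piece we have $\rr\le Cr$. This is clear for the initial pieces. Any other piece either has radius at least $\lambda$ times that of its parent, at which we did not stop, or satisfies $\Sc\ge\frac12r^{-2}$. Since $\rr(\cdot,t)$ has a positive minimum and the radius is at least halved at each step, the process ends. Together with Theorem \ref{local} iii), this also proves the second claim of i).

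A point in a piece of label $m$ fails to be pinched at $m$ radii, any two of which differ by a factor of at least $2$. The corresponding intervals $[\beta r^2,r^2/\beta]$ overlap at most $C(\beta)$ times, and $-\Lambda\le\cN\le0$. So $m\le C$.

Give a piece the weight $r^{1+\ep}(4C_1)^{-m}$. Its children of label $m+1$ have in total at most a quarter of its weight, and so do its children of label $m$. As $m$ is bounded,
\begin{equation}\label{allpieces}
\sum_{\text{all pieces}}r^{1+\ep}\le C.
\end{equation}
This and Theorem \ref{local} ii) prove i).

It remains to prove iii). On pieces with $r\le r_*$ use the weight $r(4C_1)^{-m}$ instead. It is again at least halved in each generation, so the radii of all descendants of such a piece add up to at most $Cr$. A piece whose parent has radius greater than $r_*$ satisfies $r\ge cr_*$, because either $r\ge\lambda r_*$ or $\Sc\ge\frac12r^{-2}$ on it. In the same way $\rho_b\ge cr_*$ for every $U_b$. So \eqref{allpieces} and i) give $\sum_i\ell_i\le Cr_*^{-\ep}$.
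\end{proof}

The first two theorems of the introduction now follow.

\begin{proof}[Proof of Theorem \ref{diamIntro}]
Fix $t\in[1,2)$ and a minimising geodesic $\alpha$ whose length is $\diam_{g(t)}M$. Apply Theorem \ref{cover} with $\eta=1$. Since $\alpha$ minimises, $\alpha\cap V_i$ is contained in a subarc of length at most $\ell_i$. Hence Theorem \ref{cover} iii) implies ii).

For i), take $\ep=\frac1{4p}$. For $j\ge1$ let $\alpha_j$ be the part of $\alpha$ on which $2^{-j-1}<\rr\le2^{-j}$, and let $|\alpha_j|$ be its length. Only sets $V_i$ with $\rho_i\ge c2^{-j}$ meet $\alpha_j$, so
\begin{equation}\label{first}
|\alpha_j|\le C2^{j\ep}.
\end{equation}
Next choose a maximal $2^{-j}$-separated subset of $\alpha_j$. It has at least $2^{j-1}|\alpha_j|$ elements. The balls of radius $2^{-j-1}$ about them are disjoint, lie in $\{\rr\le2^{1-j}\}$, and have volume at least $c2^{-4j}$ by (F5). Thus
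\begin{equation}\label{second}
|\alpha_j|\le C2^{3j}v_j(t),\qquad v_j(t):=\Vol_{g(t)}\{\rr(\cdot,t)\le2^{1-j}\}.
\end{equation}
By \eqref{first} and \eqref{second},
\[
\diam_{g(t)}M\le C\sum_{j\ge1}\big(2^{j\ep(p-1)}\,2^{3j}v_j(t)\big)^{1/p}.
\]
By (F6), the $j$-th term has norm at most $C2^{-j/(4p)}$ in $L^p(1,2)$. Summing over $j$ proves i).

The statement in setting ({\bf A}) follows, since the solution is smooth on $[0,T/2]$ and the diameter of $M$ is at most that of a connected cover.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intIntro}]
We may assume $\eta\le1$. Apply Theorem \ref{cover} with $\ep=3-2p$. The set $M\setminus\cB_\eta(t)$ is covered by those $V_i$ for which the second alternative in ii) holds. By volume comparison, each of them contributes at most $C\rho_i^{4-2p}\le C\ell_i\rho_i^\ep$ to the integral.
\end{proof}

\section{Local estimates near $S^2\times\R^2$}\label{sec:local}

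In this section we prove Theorem \ref{local}. The solution may be any Ricci flow on a closed four-manifold and a time interval $[0,T)$. Points $X$ have time at least $1$, and only (F1)--(F3) are used.

Fix $\ep,\eta\in(0,1]$ and an integer $N\ge4/\ep$. Constants $C,c$ depend only on $N$. We shall choose, in this order, $\theta>0$ small, $\delta>0$ small and $L_0$ large. Constants $C_\theta$ may depend on $\theta$ as well as on $N$.

For a tensor $h$ on a region $S^2\times Q$, and $L\ge1$, set
\[
\|h\|_L=\max_{|j|\le N}L^{|j|}\,\|\partial_y^jh\|_{C^{4,1/2}(\bar g_1)}.
\]
A \emph{sheet} $\Sigma$ consists of a time $s\ge\frac12$, a \emph{scale} $\rho\le\frac1{10}$, an \emph{aspect ratio} $L\ge10$ and a smooth embedding $\Phi:\cC(10L)\to M$ such that
\[
h:=\rho^{-2}\Phi^*g(s)-\bar g_1\quad\text{satisfies}\quad\|h\|_L\le\delta.
\]
Its \emph{core} is $\Phi(\cC(L))$. Its \emph{size}, \emph{weight} and \emph{predicted extinction time} are
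\[
\ell=L\rho,\qquad w(\Sigma)=\ell\rho^\ep,\qquad D=s+\rho^2.
\]
A point $X=(x,t)$ \emph{lies over} $\Sigma$ if $0<t-s\le\ell^2/4$ and some centre of $X$ at time $s$ belongs to the core.

\begin{lem}\label{over}
If $X=(x,t)$ lies over $\Sigma$, then $\Sc(X)\ge\frac12\rho^{-2}$ and $t-s\le4\rho^2$. The set of all points lying over $\Sigma$ has $\diam^*\le10\ell$.
\end{lem}

\begin{proof}
The ball in (F2) is contained in the image of $\Phi$, where $\Sc\ge\frac9{10}\rho^{-2}$. Since $\Sc\ge-4$ everywhere, $\int\Sc\,d\nu_{X;s}\ge\frac12\rho^{-2}$. The first two claims follow from (F3). The core has diameter at most $4\ell$, so $W_s(X,X')\le4\ell+2\sqrt{76}\,\rho\le10\ell$ for any two points over $\Sigma$.
\end{proof}

To pass from one sheet to a later one, we need to know that centres move slowly. The next lemma is applied after rescaling. For $s'=t$, the only centre is $x$ itself.

\begin{lem}\label{track}
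For $b\ge1$ there is $C(b)$ with the following property. Let $\Psi:\cC(L)\to M$ be an embedding, $X=(x,t)$, and $s\le s'\le t\le s+b$. Assume that $|\nabla y_i|,|\Delta y_i|\le b$ with respect to $\Psi^*g$ at all times in $[s,s']$. If some centre of $X$ at time $s$ lies in $\Psi(\cC(a))$, where $a+C(b)\le L$, then all centres of $X$ at time $s'$ lie in $\Psi(\cC(a+C(b)))$.
\end{lem}

\begin{proof}
Let $y^0$ be the $\R^2$-coordinate of the given centre. For $H\ge1$ take a function $\varphi:\R^2\to[0,H]$ which vanishes on $y^0+Q(9b^{3/2})$, equals $H$ outside $y^0+Q(9b^{3/2}+H)$, and has first and second derivatives bounded by an absolute constant. Regard it as a function on $M$, equal to $H$ outside the image of $\Psi$. By (F2), $\int\varphi\,d\nu_{X;s}\le H/4$. Moreover
\[
\frac d{ds}\int\varphi\,d\nu_{X;s}=-\int\Delta\varphi\,d\nu_{X;s}\le Cb^2 .
\]
So $\int\varphi\,d\nu_{X;s'}\le H/2$ if $H=H(b)$ is large. Then $\{\varphi<H\}$ has $\nu_{X;s'}$-measure at least $\frac12$, and it meets the closed ball of radius $9\sqrt b$ about any centre at time $s'$.
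\end{proof}

Cylindrical points supply sheets of arbitrarily small weight.

\begin{lem}\label{start}
There is an absolute constant $C_0\ge10$ such that the following holds for $\kappa\in(0,1)$ and $\zeta\le\zeta(N,\delta,\kappa)$. Let $\diam^*F\le r$, and let $X=(x,t)\in F$ be $(\zeta,r)$-cylindrical. Assume that every point of $F$ either has time $t$ or is $(\zeta,r)$-cylindrical. Then all points of $F$ lie over one sheet with $\rho=\kappa r$, $\ell=C_0r$ and $D=t$, and their times differ from $t$ by at most $\rho^2/2$.
\end{lem}

\begin{proof}
Let $\Psi$ be the embedding belonging to $X$. Let $X'=(x',t')\in F$ and $s_0=t-2r^2$. Then $r^2\le t'-s_0\le3r^2$, and $W_{s_0}(X,X')\le r$ by (F1). A centre $z'$ of $X'$ at time $s_0$ is therefore within distance $15r$ of a centre of $X$, and so lies in $\Psi(\cC(50))$. If $X'$ is cylindrical, then $\Sc(z',s_0)$ is close both to $1/(t-s_0)$ and to $1/(t'-s_0)$. Hence $|t'-t|\le\kappa^2r^2/2$ for small $\zeta$.

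By Lemma \ref{track}, with an absolute $b$, the centres of $X'$ at time $s=t-\kappa^2r^2$ lie in $\Psi(\cC(C_0))$. For small $\zeta$, the map $\Phi(\omega,y)=\Psi(\omega,\kappa y)$ defines the required sheet at time $s$, with $L=C_0/\kappa$.
\end{proof}

We now follow a sheet until its spheres have shrunk by the factor $\theta$. Rescale and shift time so that $\rho=1$ and $s=0$. Fix a cut-off function $\chi$ which equals $1$ on $Q(9)$ and is supported in the interior of $Q(10)$. Let $k(t)$ be the bounded solution of the Lichnerowicz heat equation on $(S^2\times\R^2,\bar g_{1-t})$ with
\[
k(0)=h_0:=\chi(y/L)\,h,\qquad\text{so that }\|h_0\|_L\le C\delta.
\]
The next lemma says that $k$ describes the solution up to quadratic errors, uniformly in $L$. Its proof uses standard parabolic theory and is given in Appendix A.

\begin{lem}\label{lin}
Let $\delta\le\delta(N,\theta)$ and $L\ge L_0(N,\theta,\delta)$. For those $t\in[0,1-\theta^2]$ at which $g(t)$ is defined, there are diffeomorphisms $\psi_t$ of $S^2\times\R^2$, moving points by at most $C_\theta$, such that $\Phi_t=\Phi\circ\psi_t$ satisfies, on $\cC(4L)$,
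\begin{itemize}
\item[i)] $\|\Phi_t^*g(t)-\bar g_{1-t}\|_{C^2}\le C_\theta\delta$;
\item[ii)] $\|\Phi_t^*g(t)-\bar g_{1-t}-k(t)\|_L\le C_\theta\delta^2$ for $t=1-\theta^2$.
\end{itemize}
Moreover $|\nabla y_i|,|\Delta y_i|\le C_\theta$ on $\cC(4L)$ with respect to $\Phi^*g(t)$.
\end{lem}

We can now prove the main local result.

\begin{thm}\label{step}
There is $K=K(N)$ such that, for suitable $\theta,\delta,L_0$, the following holds. Let $\Sigma$ be a sheet with $L\ge L_0$, and put $s'=s+(1-\theta^2)\rho^2$.
\begin{itemize}
\item[i)] If $t\le s'$, the points at time $t$ lying over $\Sigma$ form a subset of $\cB_\eta(t)$ of $g(t)$-diameter at most $10\ell$.
\end{itemize}
If $s'<T$, there are at most $C\theta^{-4}$ sheets $\Sigma'$ at time $s'$, the \emph{children} of $\Sigma$, such that:
\begin{itemize}
\item[ii)] $\frac12\theta\rho\le\rho'\le2\theta\rho$, $\ell'\le\ell$ and $|D'-D|\le\frac14K\delta\rho^2$. Every point with time greater than $s'$ which lies over $\Sigma$ lies over a child.
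\item[iii)] For every $t\in\R$, the children with $|D'-t|\le K\delta\rho'^2$ have total weight at most $\frac14w(\Sigma)$.
\end{itemize}
\end{thm}

\begin{proof}
We normalise $\rho=1$ and $s=0$. Let $X=(x,t)$ lie over $\Sigma$, and let $t'=\min\{t,s'\}$. By Lemmas \ref{over}, \ref{track} and \ref{lin}, if $L_0$ is large then
\begin{equation}\label{centres}
\text{the centres of $X$ at time $t'$ lie in }\Phi_{t'}(\cC(2L)).
\end{equation}
For $t\le s'$, this and Lemma \ref{lin} i) prove i), once $\delta$ is small in terms of $\theta$ and $\eta$.

\medskip
\noindent\emph{Step 1: the linear solution.}
The Lichnerowicz Laplacian of $\bar g_\tau$ is $\Delta_y+\frac1{2\tau}\Delta^{S^2}$. Here $\Delta^{S^2}$ is the Lichnerowicz Laplacian of the unit sphere, which acts on the spherical, mixed and flat components of a tensor as on symmetric $2$-tensors, $1$-forms and functions respectively. Its eigenvalues are $-l(l+1)$. Between $\tau=1$ and $\tau=\theta^2$, the $l$-th eigenspace is therefore multiplied by $\theta^{l(l+1)}$. On $1$-forms $l\ge1$, and on trace-free symmetric $2$-tensors $l\ge2$. Consequently
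\begin{equation}\label{modes}
k(s')=\delta\big(\phi_0\gamma+\theta^2\phi_1\gamma+A+k^\perp\big),
\end{equation}
where $\phi_0=\phi_0(y)$, the function $\phi_1(\cdot,y)$ is a first spherical harmonic for each $y$, and $A=A_{ij}(y)dy_idy_j$. These three are obtained by applying $e^{s'\Delta_y}$ to the corresponding components of $h_0/\delta$, so they have $\|\cdot\|_L\le C$. The spherical, mixed and flat components of $k^\perp$ have norms $\|\cdot\|_L$ at most $C\theta^6$, $C\theta^2$ and $C\theta^2$.

Put $u(\xi)=\phi_0(L\xi)$. Then $\|u\|_{C^N(\R^2)}\le K/4$ for some $K=K(N)\ge1$.

\medskip
\noindent\emph{Step 2: a decomposition into squares.}
Let $\sigma_1$ be a power of $2$ with $\frac12\theta^{3/N}<\sigma_1\le\theta^{3/N}$. Tile $Q(2)$ by $4\sigma_1^{-2}$ translates of $Q(\sigma_1)$. On each tile let $P$ be the Taylor polynomial of $u$ of degree $N-1$ at the midpoint. On the concentric square of $40$ times the size,
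\begin{equation}\label{taylor}
\sigma_1^{|j|}\,|\partial^j(u-P)|\le C\sigma_1^N\le C\theta^3\qquad(|j|\le N).
\end{equation}
Subdivide each tile dyadically, stopping at a square $q$ as soon as
\[
\osc_qP\le c_1\theta^2 .
\]
The constant $c_1=c_1(N)$ is chosen below. Since $|\nabla P|\le C$, each final square $q=\xi_0+Q(\sigma)$ has $c\theta^2\le\sigma\le\sigma_1$. So there are at most $C\theta^{-4}$ final squares, and $\sigma$ takes at most $C|\log\theta|$ values. Define
\[
P_q(\xi)=\theta^{-2}\big(P(\xi_0+2\sigma\xi)-P(\xi_0)\big).
\]
Then $|P_q|\le c_1$ on $Q(\frac12)$. All norms on the polynomials of degree less than $N$ are equivalent. We may therefore fix $c_1(N)$ so small that, for every $L'\ge1$,
\begin{equation}\label{half}
\|P_q(y/L')\gamma\|_{L'}\le\tfrac12\quad\text{on }\cC(10L').
\end{equation}

\medskip
\noindent\emph{Step 3: the children.}
To each final square we associate
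\[
\rho'^2=\theta^2+\delta u(\xi_0),\qquad L'=2\sigma L/\rho',\qquad\Phi'=\Phi_{s'}\circ G,
\]
where $G(\omega,y)=(\mu(\omega),L\xi_0+\rho'By)$. Here $B=(I+\delta A(L\xi_0))^{-1/2}$, and $\mu$ is a M\"obius transformation, $O(\delta)$-close to the identity, with
\[
\mu^*\big((1+\delta\phi_1(\cdot,L\xi_0))\gamma\big)=\gamma+O(\delta^2).
\]
It exists because multiples of $\gamma$ by first spherical harmonics are the Lie derivatives of $\gamma$ along conformal vector fields. For small $\theta$ and $\delta$ we have $G(\cC(10L'))\subseteq\cC(3L)$. For large $L_0$ we have $L'\ge10$ and $\ell'=2\sigma L\ge4$.

We claim that, on $\cC(10L')$,
\begin{equation}\label{child}
\rho'^{-2}\Phi'^*g(s')-\bar g_1=\delta P_q(y/L')\gamma+\mathcal E,\qquad\|\mathcal E\|_{L'}\le(C\sigma_1+C_\theta\delta)\,\delta.
\end{equation}
The operation $\rho'^{-2}G^*$ multiplies spherical, mixed and flat components by at most $C\theta^{-2}$, $C\theta^{-1}$ and $C$. It turns the derivative $L'\partial_y$ into $2\sigma L\partial_y$, up to the matrix $B$. Insert \eqref{modes} into Lemma \ref{lin} ii) and consider the terms one at a time.
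\begin{itemize}
\item The error in that lemma contributes $C_\theta\delta^2$, and $\delta k^\perp$ contributes $C\theta\delta$.
\item Freeze $\phi_0,\phi_1,A$ at $y=L\xi_0$. By the choice of $\rho',\mu,B$, the frozen terms together with $\bar g_{\theta^2}$ give $\bar g_1$, up to $C_\theta\delta^2$.
\item The differences between $\phi_1,A$ and their frozen values contribute $C\sigma\delta$.
\item The remaining term is $\delta\rho'^{-2}\big(u(\xi_0+2\sigma By/L')-u(\xi_0)\big)\mu^*\gamma$. Replacing $u$ by $P$ costs $C\theta^{-2}\sigma_1^N\delta\le C\theta\delta$. For derivatives of order at most $N$ this is \eqref{taylor}. For the higher ones it follows from $\|\phi_0\|_L\le C$, since the $N$-th derivatives of $P$ vanish. Replacing $\rho',B,\mu$ by $\theta,I,{\rm id}$ then costs $C_\theta\delta^2$.
\end{itemize}
Since $\theta\le\sigma_1$, this proves \eqref{child}. By \eqref{half}, the map $\Phi'$ defines a sheet with the same $\delta$, provided first $\theta$ and then $\delta$ is small.

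We have $D'=s'+\rho'^2=D+\delta u(\xi_0)$, and the inequalities in ii) follow. The core of the child contains $\Phi_{s'}(S^2\times Lq)$, so the cores cover $\Phi_{s'}(\cC(2L))$. A point over $\Sigma$ has $t-s'\le4\le\ell'^2/4$. Thus \eqref{centres} completes the proof of ii).

\medskip
\noindent\emph{Step 4: counting.}
We use the following consequence of B\'ezout's theorem, see \cite[Chapter 5]{YC}. If a square is divided into $m^2$ equal squares, then a level set of a non-constant polynomial of degree less than $N$ meets at most $Cm$ of them.

Let $v=(t-D)/\delta$. A child as in iii) satisfies $|u(\xi_0)-v|\le2K\theta^2$. Suppose that its square $q$ has $\sigma<\sigma_1$, and let $\hat q$ be the dyadic parent of $q$. By \eqref{taylor} and \eqref{half}, $|P-v|\le C\theta^2$ on $\hat q$. On the other hand $\osc_{\hat q}P>c_1\theta^2$. So $\hat q$ meets one of the level sets
\[
\{P=v+ic_1\theta^2\},\qquad i\in\mathbb Z,\quad|i|\le C.
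\]
For each $\sigma$, a tile therefore contains at most $C\sigma_1/\sigma$ such squares $q$. This is also true for $\sigma=\sigma_1$. Summing over sizes and tiles gives $\sum\sigma\le C\sigma_1^{-1}|\log\theta|$. Since $w(\Sigma')\le2\sigma(2\theta)^\ep w(\Sigma)$, the total weight in iii) is at most
\[
C\theta^{\ep-3/N}|\log\theta|\,w(\Sigma).
\]
As $N\ge4/\ep$, this is at most $\frac14w(\Sigma)$ for small $\theta$.
\end{proof}

Iterating Theorem \ref{step} gives the covering which was used in Section \ref{sec:global}.

\begin{proof}[Proof of Theorem \ref{local}]
Let $\kappa$ be small, to be fixed at the end. Constants $C_*$ depend on $N,\theta,\delta,L_0$ but not on $\kappa$. By Lemma \ref{start}, all points of $E$ lie over a sheet $\Sigma_0$ with $D=t$ and
\[
w(\Sigma_0)=C_0\kappa^\ep r^{1+\ep}.
\]
We build a tree of sheets with root $\Sigma_0$, keeping only sheets over which some point of $E$ lies.
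\begin{itemize}
\item If $L<L_0$, stop. The points of $E$ over the sheet form a set $E_a$, with $r_a=10\ell$.
\item If $L\ge L_0$ and $t\le s'$, stop. The points of $E$ over the sheet form a set $U_b$, with $\rho_b=\rho$.
\item Otherwise pass to the children.
\end{itemize}
By Lemma \ref{over}, the scales in the tree are bounded below in terms of $\max_M\Sc_{g(t)}$, so the tree is finite. By Theorem \ref{step} ii), the sets $E_a$ and $U_b$ cover $E$. Lemma \ref{over} gives $\diam^*E_a\le r_a$ and iii). Theorem \ref{step} i) gives $U_b\subseteq\cB_\eta(t)$ and $\diam_{g(t)}U_b\le10\ell$.

Call a sheet of the tree \emph{active} if it and all its ancestors satisfy $|D-t|\le K\delta\rho^2$. The root is active, and by Theorem \ref{step} iii) the active sheets have total weight at most $2w(\Sigma_0)$.

Let $\Sigma$ be a non-active child of an active sheet, and let $\Sigma''$ be a descendant of $\Sigma$ in the tree. Summing the bounds of Theorem \ref{step} ii) gives $|D''-D|\le\frac12K\delta\rho^2$, and so $|D''-t|\ge\frac12K\delta\rho^2$. But a point at time $t$ lies over $\Sigma''$, so $|D''-t|\le3\rho''^2$ by Lemma \ref{over}. Hence $\Sigma''$ is at most $C_*$ generations below $\Sigma$. Each sheet has at most $C\theta^{-4}$ children, and each child has smaller weight. It follows that the whole tree has weight at most $C_*\kappa^\ep r^{1+\ep}$.

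For the leaves we have $r_a^{1+\ep}\le C_*\ell\rho^\ep$, because $\ell<L_0\rho$, and $\rho_b^\ep\diam_{g(t)}U_b\le10\ell\rho^\ep$. Also $r_a,\rho_b\le10L_0\kappa r$. Choosing $\kappa$ small, and then $\zeta$ as in Lemma \ref{start}, finishes the proof.
\end{proof}

\section{Estimates for the set of singular times}

In Section \ref{sec:local} we counted the children along one level set of $u$. To treat all times at once, we count instead those near the critical set of $u$, and show that no cylindrical singularity lies over the others. We keep the notation of that section, with $\eta=1$.

Put $a_0=c_1/5$, and let $b_0=b_0(N)$ be small compared with $a_0$. A sheet is \emph{tilted} if
\[
\|h-\delta\,(a\cdot y/L)\gamma\|_L\le b_0\delta\qquad\text{for some }a\in\R^2\text{ with }|a|\ge a_0.
\]

\begin{lem}\label{tilt}
The constants in Theorem \ref{step} can be chosen so that the following also holds.
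\begin{itemize}
\item[i)] The children of $\Sigma$ which are not tilted have total weight at most $\frac14w(\Sigma)$.
\item[ii)] If $\Sigma$ is tilted, then every child is tilted and has $L'\le L/2$.
\item[iii)] On the core of any tilted sheet, $\rho^2\Sc$ has oscillation at least $a_0\delta$.
\end{itemize}
\end{lem}

\begin{proof}
We may assume that $\|\mathcal E\|_{L'}\le b_0\delta/2$ in \eqref{child}. Suppose that a final square $q$ satisfies
\begin{equation}\label{nearlin}
\sigma<\sigma_1\qquad\text{and}\qquad\osc_{Q(1/2)}\partial_iP_q\le b_1\quad(i=1,2).
\end{equation}
The first condition gives $\osc_{Q(3/2)}P_q>c_1$. The second shows that the non-linear coefficients of $P_q$ are at most $Cb_1$. If $b_1=b_1(N)$ is small, it follows that $|\nabla P_q(0)|\ge a_0$ and that the child is tilted.

So for a child which is not tilted, either $\sigma=\sigma_1$, or $\osc_q\partial_iP>b_1\theta^2/(2\sigma)$ for some $i$. We also have $|\partial_iP|\le C\theta^2/\sigma$ on $q$. In the second case $q$ therefore meets one of at most $C$ level sets of the non-constant polynomial $\partial_iP$, and these levels depend only on $\sigma$. Step 4 of the proof of Theorem \ref{step} now gives i).

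Let $\Sigma$ be tilted. Then $|\nabla u-a|\le C(b_0+L^{-1})$ on $Q(3)$, so $|\nabla P|\ge a_0/2$ on every tile, by \eqref{taylor}. Hence every final square has $\sigma\le C\theta^2$. As $|\nabla^2P|\le C$, we get $\osc_{Q(1/2)}\partial_iP_q\le C\sigma^2\theta^{-2}\le C\theta^2$. For small $\theta$, condition \eqref{nearlin} holds and $L'\le C\theta L\le L/2$. This is ii).

Finally, on a tilted sheet $\rho^2\Sc=1-\delta\,a\cdot y/L+O(b_0\delta+\delta^2)$, which implies iii).
\end{proof}

\begin{thm}\label{count}
For $\ep\in(0,1]$ there are $\zeta>0$ and $C_*<\infty$ with the following property. For $0<r_1<r\le\frac1{10}$ there is $r_2=r_2(\ep,r,r_1)\in(0,r_1)$ such that, if $\diam^*F\le r$ and every point of $F$ is $(\zeta,r')$-cylindrical for all $r'\in[r_2,r]$, then the times of the points of $F$ lie in at most $C_*(r/r_1)^{1+\ep}$ intervals of length $4r_1^2$.
\end{thm}

\begin{proof}
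Say that $X=(x,t)$ is \emph{well placed} over a sheet if it lies over it and $t-s\ge\rho^2/8$. Suppose that $X\in F$ is well placed over $\Sigma$, and that $3r_2\le\rho\le r/2$. Then $X$ is $(\zeta,\sqrt{t-s})$-cylindrical. Comparing the two resulting values of the scalar curvature at a centre gives
\[
|t-s-\rho^2|\le C(\delta+\zeta)\rho^2\le\tfrac12\theta^2\rho^2 .
\]
So if $L\ge L_0$, then $X$ is well placed over a child. If $L<L_0$ and $\zeta$ is small, then $\rho^2\Sc$ has oscillation at most $C\zeta<a_0\delta$ on the core, and $\Sigma$ is not tilted.

It follows that no point of $F$ is well placed over a tilted sheet with $\theta r_1/2\le\rho\le r/2$ and $\ell\le C_0r$. Indeed, by Lemma \ref{tilt} ii) such a point would be well placed over a tilted sheet with $L<L_0$ after at most $\log_2\frac{2C_0r}{\theta r_1}$ generations. We choose $r_2$ so small that the scales of all these generations exceed $3r_2$.

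By Lemma \ref{start}, all points of $F$ are well placed over a sheet of scale $\kappa r$ and size $C_0r$. Starting from it, we replace each sheet with $\rho>r_1$ as follows.
\begin{itemize}
\item If $L\ge L_0$, distribute its points among its children. Only children which are not tilted receive points, so the weight drops by a factor $\frac14$.
\item If $L<L_0$, its points form a set with $\diam^*\le10L_0\rho$. Apply Lemma \ref{start} with this radius. If $\kappa=\kappa(\ep)$ is small, then $10L_0\rho\le r$, and the new sheet has at most half the scale and half the weight.
\end{itemize}
The final sheets have $r_1/C_*\le\rho\le r_1$ and total weight at most $C_0r^{1+\ep}$. Each has weight at least $\rho^{1+\ep}$, so there are at most $C_*(r/r_1)^{1+\ep}$ of them. By Lemma \ref{over}, the times of the points over one of them lie in an interval of length $4r_1^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{timeIntro}]
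We use the following results of Fang-Li, see \cite[Section 1]{FL2} and \cite{FL3}. The singular set of $Z$ is the union of three sets:
\begin{itemize}
\item a set $\mathcal S^1$ of $d_Z$-Hausdorff dimension at most $1$;
\item a set of points with a flat cone as a tangent flow;
\item a set $\mathcal S_{\rm cyl}$ of points at which every tangent flow is the shrinking $S^2\times\R^2$.
\end{itemize}
Here $\R P^2\times\R^2$ is excluded by orientability. Time differences are bounded by $d_Z^2$, so the times of $\mathcal S^1$ form a set of dimension at most $\frac12$. It remains to consider $\mathcal S_{\rm cyl}$. After scaling and shifting time, we may assume that the approximating flows begin at time $0$ and that all points considered have time greater than $1$.

Fix $\ep\in(0,1]$, and take $\zeta$ from Theorem \ref{count}. For $z\in\mathcal S_{\rm cyl}$ choose points $X_i(z)\to z$ in the approximating flows. Metrics and kernels converge smoothly on the regular part, both in the convergence to $Z$ and in the convergence to the tangent flow. So there is $r(z)>0$ with the following property: for every $r_2>0$ and all large $i$, the point $X_i(z)$ is $(\zeta,r')$-cylindrical for all $r'\in[r_2,r(z)]$.

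Write $\mathcal S_{\rm cyl}$ as a countable union of sets $E$, each of which has diameter at most $r/2$ and satisfies $r(z)\ge r$, for some $r=r(E)\le\frac1{10}$. Let $r_1<r$, and take finitely many points of $E$ whose times are $5r_1^2$-separated. Applying Theorem \ref{count} to the corresponding points $X_i(z)$, for large $i$, shows that there are at most $C_*(r/r_1)^{1+\ep}$ of them. Thus the set of times of $E$ has upper Minkowski dimension at most $\frac{1+\ep}2$. The times of $\mathcal S_{\rm cyl}$ therefore have Hausdorff dimension at most $\frac{1+\ep}2$, and $\ep$ was arbitrary.
\end{proof}

\section{Appendix A}

\begin{proof}[Proof of Lemma \ref{lin}]
We first solve the Ricci-DeTurck flow on all of $S^2\times\R^2$, with background $\bar g_{1-t}$ and initial metric $\bar g_1+h_0$. For $\hat g=\bar g_{1-t}+\hat h$ the equation is
\begin{equation}\label{rdt}
\partial_t\hat h=\Delta_{\rm Lich}\hat h+\mathcal Q_t(\hat h,\bar\nabla\hat h,\bar\nabla^2\hat h),
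\end{equation}
where $\mathcal Q_t$ is smooth, vanishes to second order at zero, and does not depend on $y$. The derivatives $\partial_y$ commute with the linear part. Hence the Schauder estimates on $[0,1-\theta^2]$ hold in the parabolic versions of the norm $\|\cdot\|_L$, with a constant $C_\theta$ independent of $L$. By the product and chain rules, the quadratic estimates for $\mathcal Q_t$ in these norms are also independent of $L$. For small $\delta$, the contraction principle gives a solution with
\begin{equation}\label{global}
\|\hat h(t)\|_L\le C_\theta\delta,\qquad\|\hat h(t)-k(t)\|_L\le C_\theta\delta^2.
\end{equation}

Next we compare $\hat g$ with $g$. We proceed in time steps $t_j=j/J$, where $J=J(\theta)$ is a large integer, and we put $d=L/J$ and $L_j=9L-4jd$. Suppose that $\psi_{t_j}$ has been constructed, starting from $\psi_0={\rm id}$. Let $e_j$ be the $C^{4,1/2}$ norm of $\Phi_{t_j}^*g(t_j)-\hat g(t_j)$ on $\cC(L_j)$, so that $e_0=0$. Assume that $e_j\le\delta$.

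By pseudolocality (\cite[Section 10]{Per}, \cite{Lu}) and Shi's local estimates with initial derivative bounds (\cite[Chapter 3]{MT}), if $J$ is large then
\begin{equation}\label{curv}
|\Rm|+|\nabla\Rm|+|\nabla^2\Rm|\le C_\theta\quad\text{on }\Phi_{t_j}(\cC(L_j-d))\times[t_j,t_{j+1}].
\end{equation}
Join $\Phi_{t_j}^*g(t)$ to $\bar g_{1-t}$ by a cut-off function in a unit collar of the boundary of $\cC(L_j-d)$. This gives complete metrics on $S^2\times\R^2$ which are uniformly equivalent to $\bar g_1$ and are bounded in $C^2$ together with their time derivatives. Let $v_t$ be the harmonic map heat flow from these metrics to $\bar g_{1-t}$, with $v_{t_j}={\rm id}$. For $J$ large it exists on $[t_j,t_{j+1}]$, is bounded in the parabolic space $C^{2,1/2}$, and stays $C^1$-close to the identity. In particular each $v_t$ is a diffeomorphism. Set $\psi_t=\psi_{t_j}\circ v_t^{-1}$.

Away from the collar, $\Phi_t^*g(t)-\bar g_{1-t}$ solves \eqref{rdt}. Schauder estimates bound it in $C^{4,1/2}$ on $\cC(L_j-2d)$. The difference $S=\Phi_t^*g(t)-\hat g(t)$ satisfies there a linear parabolic system with scalar principal part $a^{pq}\bar\nabla_p\bar\nabla_q$ and bounded coefficients. Therefore
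\[
\partial_t|S|^2\le a^{pq}\bar\nabla_p\bar\nabla_q|S|^2+C_\theta|S|^2 .
\]
By the maximum principle,
\[
|S|^2\le C_\theta e^{C_\theta(t-t_j)}\Big(e_j^2+e^{-(L_j-2d)}(\cosh y_1+\cosh y_2)\Big).
\]
So $|S|\le C_\theta(e_j+e^{-d/2})$ on $\cC(L_j-3d)$. Schauder estimates give the same bound in $C^{4,1/2}$ on $\cC(L_{j+1})$. By induction $e_j\le C_\theta e^{-d/2}$ for all $j\le J$, and this is at most $\delta$ if $L_0$ is large. The construction thus continues up to time $1-\theta^2$, or as long as $g$ is defined, and $L_j\ge5L$ throughout.

The bound on $S$ and \eqref{global} give i). At $t=1-\theta^2$, interior estimates bound the $C^{N+5}$ norm of $S$ on $\cC(4L)$ by $C_\theta e^{-d/2}$. Hence
\[
\|S\|_L\le C_\theta L^Ne^{-L/(2J)}\le\delta^2\qquad\text{for }L\ge L_0,
\]
and ii) follows from \eqref{global}. Finally, integrating \eqref{curv} in time bounds $\Phi^*g(t)$, its inverse and its first derivatives on $\cC(4L)$ by $C_\theta$. This proves the last claim.
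\end{proof}

\end{document}
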